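\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\g}{\mathfrak g}
\newcommand{\st}{\operatorname{st}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\PP}{\mathbb P}

\begin{document}
\title{Incompressible complexes in closed locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a right angled Coxeter group whose graph has no induced cycle of length $4$, $5$ or $6$ virtually embeds into every cocompact lattice in every non-compact simple Lie group of sufficiently large dimension. In particular, such lattices contain undistorted hyperbolic subgroups of large cohomological dimension.
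\end{abstract}

\maketitle

\section{Introduction}

Kahn and Markovic \cite{KM12} found closed incompressible immersed surfaces in all closed hyperbolic three-manifolds. Hamenst\"adt \cite{H15} extended their construction to the closed rank one locally symmetric spaces other than the even dimensional hyperbolic manifolds, and these were treated by Kahn and Rao \cite{KR25}. In higher rank, surface subgroups were obtained by Kahn, Labourie and Mozes \cite{KLM24} for a large class of Lie groups, and in \cite{G26} for $PSL(n,\mathbb R)$, $n>3$.

Much less is known about subgroups of higher dimension. Some come from totally geodesic submanifolds, and reflection groups provide others in particular arithmetic lattices \cite{DLMR26}. However, division algebras of prime degree $p$ give rise to cocompact lattices in $SU(p-1,1)$ and $SL(p,\mathbb R)$ which contain no arithmetic subgroup of a smaller semisimple group. We know of no earlier example of a hyperbolic subgroup of infinite index and cohomological dimension at least three in such a lattice. The goal of this paper is a construction of higher dimensional subgroups which works in every cocompact lattice of large dimension.

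Call a finite graph \emph{$7$-large} if it has no induced cycle of length $4$, $5$ or $6$. The right angled Coxeter group defined by such a graph is hyperbolic \cite{D08}.

\begin{theo}\label{main}
Let $W$ be the right angled Coxeter group of a $7$-large graph. There is a number $n(W)$ with the following property. Let $G$ be a connected non-compact simple linear Lie group of dimension at least $n(W)$, and let $\Gamma<G$ be a cocompact lattice. Then $\Gamma$ contains an undistorted subgroup which is isomorphic to a subgroup of finite index in $W$.
\end{theo}

If the graph is a cycle of length at least seven, the subgroup is virtually a surface group. Januszkiewicz and \'Swi\c atkowski \cite{JS06} constructed $7$-large pseudomanifolds of every dimension, and with these we obtain a version of the surface subgroup theorem for cycles of arbitrary dimension.

\begin{coro}\label{cor}
\begin{enumerate}
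\item For every $k\geq 2$ there is a number $n_k$ with the following property. If $M$ is a closed manifold modeled on an irreducible symmetric space of non-compact type of dimension at least $n_k$, then there is an incompressible map into $M$ from a closed aspherical pseudomanifold of dimension $k$. The image in $\pi_1(M)$ is an undistorted hyperbolic subgroup of cohomological dimension $k$.
\item Cocompact lattices in connected non-compact simple linear Lie groups of sufficiently large dimension are incoherent.
\end{enumerate}
\end{coro}

The second part confirms a conjecture of Kapovich \cite{K13} for cocompact lattices in simple groups of large dimension.

The subgroups are small perturbations of a fixed representation. We identify $W$ with the vertex set of its Cayley graph. If $\Lambda<W$ has finite index and $\rho:\Lambda\to G$ is a homomorphism, then a map $\Phi:W\to G$ is \emph{$\rho$-equivariant} if $\Phi(\gamma v)=\rho(\gamma)\Phi(v)$. Its \emph{steps} are the elements $\Phi(v)^{-1}\Phi(w)$ for adjacent vertices $v,w$.

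\begin{theo}\label{perturb}
For $W$ as in Theorem \ref{main} there is a number $\ell=\ell(W)>0$ with the following property. Let $\Gamma$ be a cocompact lattice in a connected Lie group $G$, let $\Lambda<W$ have finite index, let $\rho:\Lambda\to G$ be a homomorphism and let $\Phi$ be $\rho$-equivariant. Assume that for some Euclidean norm on the Lie algebra of $G$, all steps $u$ of $\Phi$ satisfy $\Vert\Ad(u)\Vert\leq 1+\ell$. Then for every neighborhood $V$ of the identity there are a subgroup $\Lambda'<\Lambda$ of finite index, a homomorphism $\rho':\Lambda'\to\Gamma$ and a $\rho'$-equivariant map $\Phi':W\to G$ such that
\[\Phi'(v)^{-1}\Phi'(w)\in V\,\Phi(v)^{-1}\Phi(w)\quad\text{for all adjacent }v,w.\]
\end{theo}

It is essential that $\ell$ does not depend on $G$. For free groups, a perturbation theorem of this kind is due to Bowen \cite{B09}, and no bound on the steps is needed. We adopt his point of view that the perturbation is a periodic point of a subshift of finite type.

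Our argument does not cover graphs with induced cycles of length five or six. In particular, it does not produce closed three-manifold groups. We comment on this in Section \ref{remarks}.

\section{Setup and tools}\label{setup}

We first give an outline of the proof. Then we collect the facts about Coxeter groups which are used later on, and we establish a criterion for injectivity.

\subsection{Structure of the proof and outline of the paper}

In Section \ref{short} we construct quasi-isometric embeddings of $W$ into real hyperbolic spaces whose steps are arbitrarily short. The price is that the dimension becomes large. Theorem \ref{main} then follows from Theorem \ref{perturb} and Lemma \ref{criterion}.

For the proof of Theorem \ref{perturb} we look for $\Phi'$ in the form $\Phi'(v)=x_v\Phi(v)$. Here $x_v$ lies in a fine $\Gamma$-invariant net in $G$, and $x_v$ is close to $x_w$ for adjacent $v,w$. Pairs of pants are glued along disjoint curves, and the only obstruction is a linear equation. In higher dimension, the pieces also have to close up around strata of higher codimension. We control this by first constructing a \emph{random} family $(x_v)$ with a strong Markov property. This is done in Sections \ref{cubes} and \ref{stars}. We begin with Gaussian measures, which have the required symmetry only approximately once they are truncated and discretized, and we correct their marginals one at a time. The local condition which gives the Markov property is modeled on the random fields of Pickard \cite{P80}.

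In Section \ref{glueing} we show that every such Markov field can be replaced by a periodic one. We cut along walls and solve a glueing equation for each family of walls. This scheme, including the coloring of the walls, is adapted from Agol \cite{A13}. Mixing is not used anywhere.

\subsection{The geometry of right angled Coxeter groups}

Let $L$ be a finite graph with vertex set $S$. The group $W$ is generated by the involutions $s\in S$, and adjacent generators commute. A \emph{clique} is a possibly empty set $\sigma$ of pairwise adjacent vertices. We identify it with the product of its elements. Let $d$ be the maximal size of a clique. Let $\lk(\sigma)$ be the set of vertices outside $\sigma$ which are adjacent to all vertices of $\sigma$, and put $\st(\sigma)=\sigma\cup\lk(\sigma)$. For $T\subset S$, the subgroup $W_T$ generated by $T$ is a retract of $W$.

The Cayley graph of $W$ is the one-skeleton of a ${\rm CAT}(0)$ cube complex whose \emph{cubes} are the cosets $vW_\sigma$ \cite{D08}. Put
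\[B(v,T)=\{v\tau\mid \tau\subset T\text{ is a clique}\}.\]
The \emph{star} $\St(Q)=B(v,\st(\sigma))$ of the cube $Q=vW_\sigma$ is the union of the cubes which contain $Q$. A \emph{wall} is a hyperplane of the cube complex, and its \emph{carrier} is the set of endpoints of its dual edges. Two distinct walls are \emph{disjoint} if they do not cross.

We use the following standard facts, see \cite{Hg08,HW08}. Carriers and half-spaces are convex. Finitely many pairwise intersecting convex sets have a common vertex, and two disjoint convex sets are separated by a wall. Among $m$ walls which separate two given vertices, at least $m/d$ are pairwise disjoint. The closest point projection $p_Z$ onto a convex set $Z$ takes convex sets to convex sets, and so does $p_Z^{-1}$. A wall crosses $p_Z(K)$ if and only if it crosses both $K$ and $Z$. If the convex set $K$ meets $Z$, then $p_Z(K)=K\cap Z$.

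For a convex set $A$ let $A^+$ be the union of the cubes which meet $A$. This set is convex, and a vertex lies in $A^+$ if and only if it is not separated from $A$ by two disjoint walls. A wall crosses $A^+$ if and only if its carrier meets $A$.

\begin{lemma}\label{nosquare}
Assume that $L$ has no induced $4$-cycle.
\begin{enumerate}
\item There are no two pairs $h,h'$ and $k,k'$ of disjoint walls such that each of $h,h'$ crosses each of $k,k'$.
\item If $A,B$ are intersecting convex sets, then $A^+\cap B^+=(A\cap B)^+$, and $A^+\cup B^+$ is convex.
\end{enumerate}
\end{lemma}
\begin{proof}
A wall between $h$ and $h'$ crosses $k$ and $k'$, and vice versa. Thus in (1) we may assume that the four carriers pairwise intersect. A common vertex gives an induced $4$-cycle in $L$.

Suppose that two disjoint walls separate a vertex $v$ from $A\cap B$. The one which is further from $v$ separates $v$ from $A$ or from $B$, and then so does the other one. This shows the first claim in (2).

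Now let $v$ be a vertex in the convex hull of $A^+\cup B^+$ which lies in neither set. Let $h$ separate $v$ from $B^+$ and let $k$ separate $v$ from $A^+$. Then $h$ crosses $A^+$, $k$ crosses $B^+$, and $h$ crosses $k$. The carrier of $h$ meets $A$, and it is separated from $B$ by a wall $h'$ which therefore crosses $A$. Define $k'$ symmetrically. The carrier of $h$ meets both $A$ and the carrier of $k$, so $h$ crosses $k'$. Similarly $k$ crosses $h'$, and then the same reasoning shows that $h'$ crosses $k'$. This contradicts (1).
\end{proof}

\begin{theorem}[Haglund \cite{Hg08}]\label{separable}
A subgroup of $W$ which acts cocompactly on a non-empty convex subset of $W$ is an intersection of subgroups of finite index.
\end{theorem}

This applies to the groups $W_T$. The stabilizers of walls are the conjugates of the groups $W_{\st(s)}$. Hence for every $r$ there is a normal subgroup of finite index in $W$ such that distinct walls in one of its orbits have carriers at distance greater than $r$.

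\subsection{A criterion for incompressibility}

Let $o$ be the basepoint of the hyperboloid ${\bf H}^N\subset\mathbb R^{N,1}$. Let $H\in\mathfrak{so}(N,1)$ generate the unit speed translation along a geodesic through $o$. Let $G$ be a semisimple Lie group with trivial center and Lie algebra $\g$, and let $\iota:SO^0(N,1)\to G$ be a non-trivial homomorphism. We equip $\g$ with an $SO(N)$-invariant inner product for which ${\rm ad}(H)$ is symmetric.

\begin{lemma}\label{criterion}
Let $\Lambda<W$ be torsion free of finite index, and let $\Phi_0:W\to SO^0(N,1)$ be equivariant for a representation of $\Lambda$. Assume that $v\mapsto\Phi_0(v)o$ is a quasi-isometric embedding, and put $\Phi=\iota\circ\Phi_0$. If $V$ is small enough, then every homomorphism $\rho'$ as in the conclusion of Theorem \ref{perturb} is injective, with undistorted image.
\end{lemma}
\begin{proof}
We use a form of the avalanche principle \cite{GS01}. Let $g_1,\dots,g_m$ be linear maps of a Euclidean space and let $0<\eta\leq1$. Assume that the two largest singular values of each $g_i$ have ratio at most $\kappa=\eta^2/100$, and that $\Vert g_ig_{i+1}\Vert\geq\eta\Vert g_i\Vert\Vert g_{i+1}\Vert$. By the singular value decomposition, $g_i/\Vert g_i\Vert$ is $\kappa$-close to a rank one map $u_iv_i^T$ with unit vectors $u_i,v_i$, and $|\langle v_i,u_{i+1}\rangle|\geq\eta/2$. A unit vector within distance $\eta/4$ of $\pm u_{i+1}$ is stretched by $g_i$ by at least $\eta\Vert g_i\Vert/4$, and its normalized image lies within $8\kappa/\eta\leq\eta/4$ of $\pm u_i$. Hence
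\begin{equation}\label{avalanche}
\Vert g_1\cdots g_m\Vert\geq\prod_i\eta\Vert g_i\Vert/4 .
\end{equation}

Let $G$ act on the exterior power of $\g$ on which the top eigenvalue of $H$ is simple. There are $a,a'>0$ such that an element of $SO^0(N,1)$ which moves $o$ a distance $t$ has norm $e^{at}$, and its two largest singular values have ratio $e^{-a't}$. Cut a geodesic in $W$ into segments of length $b$, and let $g_i$ be the product of the steps of $\Phi$ along the $i$-th segment. By the Morse lemma, the above assumptions hold with a number $\eta$ independent of $b$ once $b$ is large, and $\Vert g_i\Vert$ grows exponentially with $b$.

Since $\Phi$ has only finitely many steps, the assumptions persist for $\Phi'$ if $V$ is small, with $\eta/2$ in place of $\eta$. By (\ref{avalanche}), the norm of $\rho'(\gamma)$ grows exponentially with the length of $\gamma$. Thus the kernel of $\rho'$ is finite and hence trivial, and the word length of $\rho'(\gamma)$ in $\Gamma$ grows linearly.
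\end{proof}

\section{Representations with short steps}\label{short}

In this section we construct the representations which will be perturbed. As in \cite{HW08,DFWZ23}, we assign a reflection to each orbit of walls under a subgroup of finite index.

\begin{proposition}\label{model}
Assume that $L$ has no induced $4$-cycle. For every $t>0$ there are a number $N$, a torsion free subgroup $\Lambda<W$ of finite index, a homomorphism $\Lambda\to SO^0(N,1)$ and an equivariant map $\Phi_0:W\to SO^0(N,1)$ with the following property. The map $v\mapsto\Phi_0(v)o$ is a quasi-isometric embedding, and it sends adjacent vertices to points at distance at most $t$.
\end{proposition}
\begin{proof}
Put $D=|S|$ and let $0<\mu\leq 1/(2D)$. Let $r$ be a large number, and call two walls \emph{near} if their carriers have distance at most $r$. We first construct a torsion free subgroup $\Lambda$ of finite index and vectors $e_h$ in a finite dimensional Euclidean space, depending only on the $\Lambda$-orbit of the wall $h$, such that
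\begin{equation}\label{gram}
\begin{aligned}
&\langle e_h,e_h\rangle=D+\mu,\qquad \langle e_h,e_k\rangle=\mu\ \text{ if $h,k$ cross},\\
&0\leq\langle e_h,e_k\rangle\leq D\mu^2\ \text{ if $h,k$ are near and disjoint}.
\end{aligned}
\end{equation}

The walls of type $s$ correspond to the cosets $wW_{\st(s)}$. Let $\{s,s'\}$ be an edge of $L$ and put $T=\st(s)\cup\st(s')$. As $L$ has no induced $4$-cycle, $W_T$ is the amalgam of $W_{\st(s)}$ and $W_{\st(s')}$ over $W_{\st(\{s,s'\})}$. The retraction $W\to W_T$ maps the walls of type $s$ or $s'$ to the vertices of the Bass--Serre tree. Crossing walls of these types lie in a common coset of $W_T$. On the walls in one such coset, the map is a bijection which turns crossing into adjacency.

Let $\pi$ be a homomorphism of $W$ onto a finite group. Color the edges of the tree by their images in $\pi(W_T)/\pi(W_{\st(\{s,s'\})})$. By Theorem \ref{separable} we can choose $\pi$ such that for every edge $\{s,s'\}$ and any two distinct near walls, the following holds true.
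\begin{enumerate}
\item[$\bullet$] The walls lie in different orbits of $\ker\pi$.
\item[$\bullet$] If they have type $s$ or $s'$ and lie in different cosets of $W_T$, then these cosets have different images under $\pi$.
\item[$\bullet$] If they have type $s$ or $s'$ and lie in the same coset, then the edges of the tree between them have pairwise different colors.
\end{enumerate}

Let $u_0,u_1\in\mathbb R^2$ be unit vectors with inner product $\mu$. For a vertex $x$ of the tree and a color $c$, let $j_c(x)\in\{0,1\}$ be the parity of the number of edges of color $c$ between $x$ and a base vertex. Let $h$ be a wall of type $s$ or $s'$ with image $x$. Define $e_h^{ss'}$ to be the tensor product of $\bigotimes_c u_{j_c(x)}$ with the member of an orthonormal basis which is indexed by the image under $\pi$ of the coset of $W_T$ containing $h$. For near walls, the inner product of these unit vectors equals $\mu^{j}$ if the walls lie in the same coset at distance $j$ in the tree, and it vanishes otherwise. The vectors are invariant under a subgroup of finite index in $W$, since the elements of $W_T$ which preserve the colors act on the parities by translations.

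Let $e_h$ be the orthogonal sum of the vectors $e_h^{ss'}$, where $s$ is the type of $h$ and $s'\in\lk(s)$, and of a multiple of a new basis vector indexed by the $\ker\pi$-orbit of $h$. Choose this multiple so that $\langle e_h,e_h\rangle=D+\mu$. Then (\ref{gram}) holds.

Now add an orthogonal vector $o$ with $\langle o,o\rangle=-1$, and put
\[n_h=(e_h+\sqrt\mu\,o)/\sqrt D,\qquad b=\sqrt{\mu/D}.\]
The $n_h$ are spacelike unit vectors with $\langle n_h,o\rangle=-b$. They are orthogonal for crossing walls, and $\langle n_h,n_k\rangle\leq-b^2/2$ for near disjoint walls. Let $r_h$ be the reflection in $n_h$. If a path from the identity to $v$ crosses the walls $h_1,\dots,h_m$, put $\Phi_0(v)=r_{h_1}\cdots r_{h_m}$. This does not depend on the path because the reflections of crossing walls commute. The restriction of $\Phi_0$ to $\Lambda$ is a homomorphism for which $\Phi_0$ is equivariant. After adding one more coordinate on which each $r_h$ acts by $-1$, the image lies in $SO^0(N,1)$. Each step moves $o$ the distance ${\rm arccosh}(1+2b^2)$, which is at most $t$ for small $\mu$.

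Let $h_1,\dots,h_m$ be the walls crossed by a geodesic of length $m\leq r$. Then
\[r_{h_1}\cdots r_{h_m}o=o+\sum_i c_in_{h_i},\qquad c_i=2b-2\sum_{j>i}\langle n_{h_i},n_{h_j}\rangle c_j>0,\]
and the hyperbolic cosine of the distance from this point to $o$ equals $1+b\sum c_i$. Choose at least $m/d$ pairwise disjoint walls among the $h_i$, and let $C_j$ be the sum of the $c_i$ over the last $j$ of them. Then $C_{j+1}\geq(1+b^2)C_j+2b$ and hence $1+bC_j\geq(1+b^2)^j$. So the distance is at least $(m/d)\log(1+b^2)$.

Thus geodesics are mapped to $r$-local quasi-geodesics whose constants do not depend on $r$. The hyperbolicity constant of ${\bf H}^N$ does not depend on $N$ either. For large $r$, the local-to-global principle \cite{CDP90} completes the proof.
\end{proof}

\section{Random cubes}\label{cubes}

In this section and the next we fix the data of Theorem \ref{perturb}. We may assume that $\Lambda$ is torsion free, so that it acts freely on the set of cubes. Let $\g$ be the Lie algebra of $G$, and put $|Y|_v=|\Ad(\Phi(v))^{-1}Y|$. Then $|\Ad(\rho(\gamma))Y|_{\gamma v}=|Y|_v$, and the norms at adjacent vertices differ by a factor of at most $1+\ell$.

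There are three parameters, chosen in the following order. The number $\theta>0$ is small and depends only on $L$. We put
\[q=1-\theta,\qquad \ell=\theta^{d+4}.\]
The number $R$ is large depending on all previous data, and finally $\epsilon>0$ is small. The constants in $O(\cdot)$ depend only on $L$. A quantity is \emph{bounded} if it has a bound independent of $R$ and $\epsilon$, and $o(1)$ refers to $\epsilon\to0$.

A number is \emph{negligible} if it is at most $e^{-c\theta R^2}$, and \emph{moderate} if it is at most $e^{C\theta^2R^2}$, where $c,C>0$ depend only on $L$. Bounded powers of $R$ are moderate, terms $o(1)$ are negligible, and the product of a negligible number with a moderate number is negligible. The number of times these rules are applied in succession is bounded in terms of $L$, and therefore one choice of $\theta$ suffices.

\subsection{Gaussian measures}

For a cube $Q$ of dimension $k\geq0$ and a function $f:Q\to\g$, let $z_Q$ be $\theta^{(1-k)/2}$ times the alternating sum of the values of $f$. It is defined up to sign. For a function $f:B(v,T)\to\g$ define coordinates $\xi_\tau$, indexed by the cliques in $T$, by
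\[f(v\tau)=\sum_{\tau'\subset\tau}q^{|\tau\setminus\tau'|}a_{\tau'}\xi_{\tau'},\qquad a_\tau^2=\theta^{-1}(1-q^2)^{|\tau|}.\]
Every cube in $B(v,T)$ has the form $Q=v\tau_1W_{\tau_2}$ with $\tau_1\cap\tau_2=\emptyset$, and
\begin{equation}\label{expand}
z_Q=\sum_{\tau\subset\tau_1\cup\tau_2}q^{|\tau_1\setminus\tau|}(-\theta)^{|\tau_2\setminus\tau|}\theta^{(1-|\tau_2|)/2}a_\tau\,\xi_\tau .
\end{equation}
The coefficient of $\xi_\tau$ is $O(\theta^{|\tau\triangle\tau_2|/2})$. Conversely, the case $\tau_1=\emptyset$ shows that each $\xi_\tau$ is a linear combination of the $z_Q$ with coefficients $O(1)$.

Let $I_v$ be the covariance of the standard Gaussian measure on $(\g,|\cdot|_v)$. The \emph{model measure} at $v$ is the centered Gaussian measure for which $f(w)$ and $f(w')$ have covariance $\theta^{-1}q^{{\rm dist}(w,w')}I_v$. Equivalently, the $\xi_\tau$ are independent with covariance $I_v$.

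We also consider functions modulo constants. These are normalized by $f(v)=0$, and the coordinate $\xi_\emptyset$ is omitted. In either case, a centered Gaussian measure is \emph{standard} if the covariance operator of $(\xi_\tau)$ with respect to $|\cdot|_v$ is ${\rm Id}+O(\theta)$ in the operator norm.

Replacing $f$ by $f-f(v)$ changes $\xi_\tau$ by $O(\theta^{|\tau|/2})\xi_\emptyset$. So the model measure remains standard modulo constants. Hence a measure is standard if and only if its covariance lies between $1-O(\theta)$ and $1+O(\theta)$ times that of the model. In particular, if a set can be written as $B(v,T)$ for several vertices $v$, then the notion does not depend on $v$.

For a cube $Q$, let $\gamma^0_Q$ be the centered Gaussian measure on functions on $Q$ with covariance
\[\theta^{-1}q^{{\rm dist}(w,w')}(I_w+I_{w'})/2 .\]
By the choice of $\ell$, this covariance lies between $1-\theta^2$ and $1+\theta^2$ times that of the model at any vertex of $Q$. The measures $\gamma_Q^0$ are $\Lambda$-equivariant and compatible with restriction to faces.

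\subsection{Configurations}

The group $G$ is unimodular. Normalize its Haar measure so that $\Gamma\backslash G$ has volume one, and equip $\g$ with the corresponding Lebesgue measure. For each $v\in W$ choose a $\Gamma$-invariant set $\mathcal N_v\subset G$ with finite quotient, and a measurable $\Gamma$-equivariant map from $G$ onto $\mathcal N_v$ which sends each $g$ to a point $g\exp(Y)$ with $|Y|_v\leq\epsilon^2$. Let $\lambda_v$ be the image of Haar measure. We may assume that each point of $\mathcal N_v$ has positive measure, and that right multiplication by $\rho(\gamma)^{-1}$ takes the data at $v$ to the data at $\gamma v$.

A \emph{configuration} on $K\subset W$ is a family of points $x_w\in\mathcal N_w$ $(w\in K)$. The group $\Gamma$ acts on configurations by left multiplication, and $\Lambda$ acts by $(\gamma x)_{\gamma w}=x_w\rho(\gamma)^{-1}$. If all $x_w$ are close to a reference point $g\in G$, then the configuration has the coordinates
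\[f(w)=\epsilon^{-1}\log(g^{-1}x_w).\]
For fixed $R$ all coordinates which occur lie in a fixed compact set. On this set, a change of the reference point changes $f$ by a constant, up to an error $o(1)$. Moreover, in these coordinates the measure $\hat\lambda_w=\epsilon^{-\dim\g}\lambda_w$ converges weakly to Lebesgue measure, uniformly in $g$.

Let $K=B(v,T)$. In the \emph{pointed} case we fix a point $g\in G$ as reference point. In the \emph{unpointed} case we use $x_v$, and we consider $\Gamma$-invariant measures on configurations. Such a measure is called a probability measure if it has mass one on the quotient by $\Gamma$.

For each cube $Q$ of positive dimension choose a vertex $b(Q)\in Q$, equivariantly under $\Lambda$. A configuration is \emph{admissible} if for each such cube $Q\subset K$ we have $|z_Q|_{b(Q)}\leq R$ in the coordinates with reference point $x_{b(Q)}$. In the pointed case we require in addition that $|z_w|_w\leq R$ for every vertex $w\in K$.

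Let $\gamma$ be a standard Gaussian measure on $K$, taken modulo constants in the unpointed case, with density $\gamma(f)$. For admissible $x$ put
\[\gamma^\sharp(x)=\gamma(f)\prod_{w\in K}\hat\lambda_w(x_w)\qquad\text{or}\qquad\gamma^\sharp(x)=\gamma(f)\,\lambda_v(x_v)\prod_{w\not=v}\hat\lambda_w(x_w)\]
in the pointed and the unpointed case, respectively. Put $\gamma^\sharp(x)=0$ otherwise. A measure $m$ is \emph{good} for $\gamma$ if $|m-\gamma^\sharp|\leq\delta\gamma^\sharp$ for a negligible number $\delta$. This notion does not depend on the choice of $v$.

Let $U=B(v,T_0)$ with $T_0\subset T$. Define a Markov kernel $P$ which extends a configuration on $U$ to $K$ as follows. The points at the vertices $v\tau\notin U$ are chosen independently according to $\lambda_{v\tau}$, conditioned on
\begin{equation}\label{kernel}
\big|f(v\tau)-q^{|\tau\setminus T_0|}f(v(\tau\cap T_0))\big|_v\leq1 .
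\end{equation}
For a signed measure $e$ on configurations on $U$, write $e\otimes P$ for the resulting signed measure on $K$. For $T_1\subset T$, its marginal on $B(v,T_1)$ vanishes if the marginal of $e$ on $B(v,T_0\cap T_1)$ vanishes.

\begin{lemma}\label{slack}
Let $\gamma$ be standard on $K$, with marginal $\gamma_U$ on $U$.
\begin{enumerate}
\item The marginal on $U$ of a measure which is good for $\gamma$ is good for $\gamma_U$.
\item $\gamma_U^\sharp\otimes P\leq A\gamma^\sharp$ for a moderate number $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an admissible configuration on $U$. All norms in this proof are taken at $v$. We have $|z_Q|\leq(1+\theta/4)R$ for all cubes $Q\subset U$. In the unpointed case this also holds for the vertices, since $f=O(R)$. Call $\xi_\tau$ \emph{old} if $\tau\subset T_0$ and \emph{new} otherwise. The old coordinates are $O(R)$.

We claim that there is $c_1>0$, depending only on $L$, such that every extension whose new coordinates have norm at most $c_1\sqrt\theta R$ is admissible. Namely, let $Q=v\tau_1W_{\tau_2}\not\subset U$. The old coordinates contribute to (\ref{expand}) the term
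\[q^{|\tau_1\setminus T_0|}(-\sqrt\theta)^{|\tau_2\setminus T_0|}z_{\bar Q},\qquad \bar Q=v(\tau_1\cap T_0)W_{\tau_2\cap T_0}.\]
If $\tau_2\not\subset T_0$, then $|z_Q|=O(\sqrt\theta R)$. If $\tau_2\subset T_0$, then $\tau_1\not\subset T_0$, and the new coordinates occur with coefficients $O(\sqrt\theta)$. So
\[|z_Q|\leq q(1+\theta/4)R+O(c_1\theta R).\]
In both cases $|z_Q|\leq(1-\theta/2)R$ for small $c_1$. Since $\ell\leq\theta^4$ and $\epsilon$ is small, the claim follows.

Conditioned on the old coordinates, the new coordinates are Gaussian with mean $O(\theta R)$ and covariance ${\rm Id}+O(\theta)$. For large $R$, the probability that one of them has norm greater than $c_1\sqrt\theta R/2$ is negligible. Approximating integrals by Riemann sums, we find that the marginal of $\gamma^\sharp$ is good for $\gamma_U$. This shows (1).

An extension which satisfies (\ref{kernel}) has bounded new coordinates, so it is admissible. The conditional Gaussian density at this extension is at least the inverse of a moderate number. The density of $P$ with respect to the product of the measures $\hat\lambda_w$ is bounded. This shows (2).
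\end{proof}

\subsection{Compatible measures on cubes}

The measures $(\gamma_Q^0)^\sharp$ are compatible with restriction only up to negligible errors. We now remove these errors.

\begin{lemma}\label{pointed}
There are probability measures $\pi_Q^g$ on configurations on the cubes $Q$, depending measurably on $g\in G$ and equivariant under $\Gamma$ and $\Lambda$, with the following properties. The measure $\pi_Q^g$ is good for $\gamma_Q^0$ with reference point $g$, and its marginal on every face $F$ equals $\pi_F^g$.
\end{lemma}
\begin{proof}
Here $\gamma\in\Lambda$ acts on reference points by $g\mapsto g\rho(\gamma)^{-1}$. We use induction on the dimension and treat one cube $Q$ from each $\Lambda$-orbit. All constructions are measurable in $g$ and commute with $\Gamma$, so we fix $g$ and drop it from the notation.

The mass of $(\gamma_Q^0)^\sharp$ equals one up to a negligible error. This is clear for a vertex, and in general it follows from Lemma \ref{slack}. Let $\mu$ be the normalization of this measure. If $Q$ is a vertex we are done. Otherwise we correct the marginals of $\mu$ on the facets one at a time, keeping $\mu$ good.

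Let $F$ be the next facet and $F'$ the opposite facet, and let $e$ be the difference between $\pi_F$ and the marginal of $\mu$. Write $\gamma_F^\sharp$ for $(\gamma_F^0)^\sharp$. Then $e$ has total mass zero, and $|e|\leq\delta\gamma_F^\sharp$ for a negligible $\delta$. If $F''\not=F'$ is a facet which has already been corrected, then the marginal of $e$ on $F\cap F''$ vanishes.

Let $P$ and $P'$ be the kernels (\ref{kernel}) from $F$ to $F'$ and from $F'$ to $F$. Put
\[\varphi=\sum_{j\geq0}e(PP')^j,\qquad \nu=\varphi\otimes P-(\varphi P)\otimes P'.\]
Granting convergence, the marginal of $\nu$ on $F$ equals $e$, and its marginal on $F'$ vanishes. The kernels act vertex by vertex, and therefore the marginal on each of the facets $F''$ vanishes as well. By Lemma \ref{slack}, it remains to show that $|\varphi|$ and $|\varphi P|$ are at most negligible multiples of $\gamma_F^\sharp$ and $\gamma_{F'}^\sharp$. Then we can replace $\mu$ by $\mu+\nu$.

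Identify $F$ with $F'$, and let $\Vert\cdot\Vert$ be the norm for which the model measure on $F$ has density proportional to $e^{-\Vert f\Vert^2/2}$. The kernel $P$ has bounded density, and it sends $f$ to a point $f'$ with $\Vert f'-qf\Vert$ bounded. Since $q^{-2}\geq1+2\theta$, there are bounded numbers $C_1,C_2$ with
\[e^{-(1-2\theta^2)\Vert f\Vert^2/2}\leq C_1e^{-(1+2\theta^2)\Vert f'\Vert^2/2},\qquad\text{and hence}\qquad\gamma_F^\sharp P\leq C_2\gamma_{F'}^\sharp.\]
The same holds for $P'$. So for any bounded $C_3$, the first $C_3\log R$ terms of the series contribute at most $\delta\gamma_F^\sharp$ times a bounded power of $R$.

For suitable $C_3$, the remaining terms are supported in the set $\Omega$ where all values of $f$ have norm at most $3/\theta$. This set is invariant under both kernels. From any point of $\Omega$, a bounded number of steps leads to the set where all values have norm at most $1/4$, with probability bounded from below. The distribution after the next step dominates a fixed multiple of $\prod\hat\lambda_w$ on the set where all values have norm at most $1/2$. Thus a bounded power of $PP'$ satisfies the Doeblin condition on $\Omega$, uniformly in $R$ and $\epsilon$.

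As $e$ has total mass zero, the total variations of the remaining terms decay geometrically, with sum at most a bounded multiple of $\delta$. The kernels have bounded densities, and the density of $\gamma_F^\sharp$ on $\Omega$ is bounded from below. So these terms contribute at most a bounded multiple of $\delta\gamma_F^\sharp$. This gives the estimate for $\varphi$, and the one for $\varphi P$ follows.
\end{proof}

Now forget the reference point and put
\[m_Q^0=\int_G\pi_Q^g\,dg .\]
These are $\Gamma$-invariant probability measures which are $\Lambda$-equivariant and compatible with restriction to faces.

We claim that $m_Q^0$ is good for the image of $\gamma_Q^0$ modulo constants. Namely, fix an admissible configuration on $Q$. Up to errors $o(1)$, integration over $g$ amounts to integration over the additive constant in $f$. Given $f$ modulo constants, the coordinate $\xi_\emptyset=\sqrt\theta f(v)$ has mean $O(\sqrt\theta R)$ and covariance at most $2\,{\rm Id}$. Moreover $z_w=\xi_\emptyset+O(\sqrt\theta R)$ for all vertices $w$ of $Q$. So the conditions at the vertices remove only a negligible fraction of the integral. From now on we only use the unpointed case.

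\section{Random stars}\label{stars}

In this section we extend the measures $m_Q^0$ to a random configuration on all of $W$. The following lemma is the only place where we use that $L$ has no induced cycles of length five or six. For a non-empty clique $C$ put $n(C)=\bigcup_{c\in C}\st(c)$.

\begin{lemma}\label{large}
Let $C,C'$ be non-empty cliques in a $7$-large graph.
\begin{enumerate}
\item Every clique in $n(C)$ is contained in $\st(c)$ for some $c\in C$.
\item Let $Y\subset C\cup C'$ span a connected subgraph, and let $y\not=y'\in Y$. Then $\st(y)\cap\st(y')\subset\st(c)$ for some neighbor $c$ of $y$ in $Y$.
\item If $C\cup C'$ is disconnected, then $n(C)\cap n(C')$ is a clique.
\end{enumerate}
\end{lemma}
\begin{proof}
If $z,z'\in n(C)$ are adjacent, then the non-empty sets $\st(z)\cap C$ and $\st(z')\cap C$ are nested, since otherwise there is an induced $4$-cycle. This shows (1).

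For (2), let $c$ be the neighbor of $y$ on a shortest path from $y$ to $y'$ in $Y$. The path has length at most three. A vertex in $\st(y)\cap\st(y')$ which is not in $\st(c)$ would form an induced cycle of length four or five with an initial segment of the path.

Finally, two non-adjacent vertices as in (3) are joined by an induced path of length two or three through $C$, and by another one through $C'$. Together these form an induced cycle of length four, five or six.
\end{proof}

\begin{proposition}\label{starmeasure}
There are $\Lambda$-equivariant probability measures $m_Q$ on admissible configurations on the stars $\St(Q)$ with the following properties.
\begin{enumerate}
\item The marginal of $m_Q$ on every cube $F\subset\St(Q)$ equals $m_F^0$.
\item Let $Q=vW_\sigma$ and let $C\subset\lk(\sigma)$ be a non-empty clique. Then the marginal of $m_Q$ on $\bigcup_{c\in C}\St(vW_{\sigma\cup c})$ equals
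\[p_C=\prod_{\emptyset\not=D\subset C}\big(m_{vW_{\sigma\cup D}}\big)^{(-1)^{|D|+1}}.\]
\end{enumerate}
\end{proposition}

Here and below, such a product is understood to be zero if one of the measures in it vanishes. The case $|C|=1$ says that the measures $m_Q$ are compatible. For $|C|=2$, the formula says that two stars are conditionally independent given their intersection.

\begin{proof}
We use downward induction on the dimension of $Q$, treating one cube from each $\Lambda$-orbit. Simultaneously we construct standard Gaussian measures $\gamma_Q$ which satisfy the analogs of (1) and (2), such that $m_Q$ is good for $\gamma_Q$. If $\lk(\sigma)=\emptyset$, then $\St(Q)=Q$, and we take $m_Q^0$ and the image of $\gamma_Q^0$.

Now let $\lk(\sigma)\not=\emptyset$. We work in the $7$-large graph spanned by $\lk(\sigma)$, and the sets $\st(y)$ and $n(C)$ are taken in this graph. Write $[T]=B(v,\sigma\cup T)$ and $m_D=m_{vW_{\sigma\cup D}}$. By Lemma \ref{large}(1), the set in (2) equals $[n(C)]$.

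\smallskip
\emph{Step 1. The $p_C$ are probability measures which agree on overlaps.}
Let $Y$ be a connected subset of the union of two cliques. Define $p_Y$ on configurations on $\bigcup_{y\in Y}[\st(y)]$ by the same formula as $p_C$, with $D$ running over the non-empty cliques in $Y$.

Suppose that the neighbors of $y$ in $Y$ form a non-empty clique $C_y$. By Lemma \ref{large}(2), the set $[\st(y)]$ meets the domain of $p_{Y\setminus y}$ in $\bigcup_{c\in C_y}[\st(y)\cap\st(c)]$. We have
\[p_Y=p_{Y\setminus y}\cdot m_y\Big/\prod_{\emptyset\not=D\subset C_y}(m_{y\cup D})^{(-1)^{|D|+1}}.\]
By property (2) for the cube $vW_{\sigma\cup y}$, the denominator is the marginal of $m_y$ on this intersection. It is positive wherever $p_{Y\setminus y}$ is, since $m_{y\cup c}$ is a marginal of $m_c$. So $p_Y$ is obtained from $p_{Y\setminus y}$ by adding new points according to a conditional distribution of $m_y$. In particular, each $p_C$ is a probability measure with marginals $m_c$ $(c\in C)$.

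If $Y=C\cup C'$ is connected, then it has no induced cycle of length at least four. By Dirac's theorem on such graphs, it can be reduced to $C$, and also to $C'$, by successively removing vertices whose neighbors form a clique. Thus $p_C$ and $p_{C'}$ are marginals of $p_Y$. If $C\cup C'$ is disconnected, then by Lemma \ref{large}(3) the overlap of $[n(C)]$ and $[n(C')]$ is a cube $F$. Both measures restrict to $m_F^0$, by Lemma \ref{large}(1) and induction.

\smallskip
\emph{Step 2. The Gaussian measure.}
Step 1 applies word for word to the Gaussian measures, and it yields Gaussian measures $\gamma_C$ on the sets $[n(C)]$ which agree on overlaps. In the coordinates $\xi_\tau$, each $\gamma_C$ is obtained by successively adding coordinates according to conditional distributions of standard measures. So it is standard. Comparing the two product formulas shows that $p_C$ is good for $\gamma_C$. Here we use that each cube in $[n(C)]$ lies in one of the sets $[\st(c)]$.

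Define the covariance of $\xi_\tau$ and $\xi_{\tau'}$ by $\gamma_C$ if both are coordinates on some $[n(C)]$, and let it be zero otherwise. The resulting operator is ${\rm Id}+O(\theta)$. It defines a standard Gaussian measure $\gamma_Q$ on $\St(Q)$ with marginals $\gamma_C$.

\smallskip
\emph{Step 3. Correcting the marginals.}
Let $T_1,T_2,\dots$ be the list of all intersections of sets $n(C)$, ordered by increasing cardinality. By Step 1, the measures $p_C$ have a well defined marginal $p_j$ on $[T_j]$. By Lemma \ref{slack}, it is good for the marginal of $\gamma_Q$.

We begin with $\mu=\gamma_Q^\sharp$. Assume that $\mu$ is good and has marginal $p_i$ on $[T_i]$ for all $i<j$. Let $e$ be the difference between $p_j$ and the marginal of $\mu$ on $[T_j]$, and let $P$ be the kernel (\ref{kernel}) from $[T_j]$ to $\St(Q)$. For $i<j$, the set $T_i\cap T_j$ precedes $T_j$ in the list, so the marginal of $e$ on $[T_i\cap T_j]$ vanishes. Therefore $\mu+e\otimes P$ has marginal $p_i$ on $[T_i]$ for all $i\leq j$. By Lemma \ref{slack}, this measure is again good.

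After at most $2^{|S|}$ steps we obtain a good measure $m_Q$ which satisfies (2). It satisfies (1) as well, since each cube in $\St(Q)$ lies in one of the sets $[\st(c)]$.
\end{proof}

\begin{definition}
Let $Y\subset W$ be convex and invariant under a subgroup $H<W$. Suppose that we are given a finite set $A_v$ of \emph{labels} for each $v\in Y$, and an action of $H$ on $\bigsqcup A_v$ covering its action on $Y$. A \emph{field} is a random element of $\prod A_v$ whose law is $H$-invariant. It is \emph{periodic} if it takes only finitely many values. It is \emph{Markov} if its restrictions to any two intersecting finite convex sets $A,B$ are conditionally independent given its restriction to $A\cap B$.
\end{definition}

\begin{proposition}\label{field}
There is a $\Lambda$-invariant Markov field on $W$ whose label at $v$ is a $\Gamma$-orbit of admissible configurations on $\St(v)$. The labels at adjacent vertices are almost surely restrictions of one configuration.
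\end{proposition}
\begin{proof}
There are only finitely many labels at each vertex because $\Gamma$ is cocompact. Fix a base vertex $v_0$. Call a finite set $E$ \emph{initial} if it contains all geodesics from $v_0$ to its vertices. For such a set define
\[\mu_E=\prod_{Q\subset E}m_Q^{(-1)^{\dim Q}}\]
on configurations on $\bigcup_{v\in E}\St(v)$. The product is taken over all cubes contained in $E$.

Let $E$ and $E\cup v$ be initial, with $v\notin E$. The generators which lead from $v$ towards $v_0$ form a clique $C$, and the new cubes are the $vW_D$ with $D\subset C$. Hence
\[\mu_{E\cup v}=\mu_E\cdot m_v/p_C .\]
We claim that $\St(v)$ meets the domain of $\mu_E$ exactly in $\bigcup_{c\in C}\St(vW_c)$.

Namely, let $v'\in E$ and $u=v\tau\in\St(v')$. The vertex $v$ is not on a geodesic from $v_0$ to $v'$. So for some $c\in C$, the wall $h$ between $v$ and $vc$ separates $v$ from $v'$. We have to show that $\tau\subset\st(c)$. This is clear if $c\in\tau$. Otherwise $h$ separates $u$ from $v'$. Let $s\in\tau$ and let $k$ be the wall between $v$ and $vs$. If $k$ separates $u$ from $v'$, then $h$ and $k$ cross, since $u$ and $v'$ lie in a common cube. If it does not, then $v,vc,u,v'$ lie in the four quadrants of $h$ and $k$. In both cases $s$ commutes with $c$, which proves the claim.

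By Proposition \ref{starmeasure}, the factor $m_v/p_C$ is therefore a conditional distribution of the new points. So the $\mu_E$ form a compatible family of probability measures, and they define a random labeling of $W$. On a finite convex set $A$, its law is given by $\mu_A$. To see this, note that $A$ is initial for any base vertex in $A$, that the formula does not involve the base vertex, and that $A$ is contained in a finite convex set which also contains $v_0$. Thus the law is independent of $v_0$, and it is $\Lambda$-invariant.

If $A,B$ are finite and convex and $v_0\in A\cap B$, then $A\cup B$ is initial, and each cube in $A\cup B$ lies in $A$ or in $B$. So $\mu_{A\cup B}=\mu_A\mu_B/\mu_{A\cap B}$. Since $A^+\cap B^+=(A\cap B)^+$, this is the Markov property.
\end{proof}

\section{The glueing equation}\label{glueing}

In this section we only assume that $L$ has no induced $4$-cycle. Our goal is the following closing result.

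\begin{proposition}\label{closing}
Let $H<W$ act cocompactly on a non-empty convex set $Y$. For every $H$-invariant Markov field on $Y$ and every $r>0$, there is an $H$-invariant periodic field which has the same law on each subset of diameter at most $r$.
\end{proposition}

We first show that a Markov field can be made periodic along a sparse family of walls without losing the Markov property. From now on, the thickening $A^+$ is taken inside the convex set under consideration.

\begin{lemma}\label{modify}
Let $a$ be a Markov field with law $\PP$ on a convex set $Y$. Let $h_i$ be walls which do not cross $Y$ and whose carriers meet $Y$ in non-empty sets $Z_i$ of mutual distance at least $5d$. For each $i$ let $\beta_i$ be a random variable with finitely many values, each of which determines a labeling of $Z_i$. Assume that on each subset of $Z_i$ of diameter at most $6d$, this labeling has the same law as $a$.

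Then there is a canonical joint law of a labeling $a'$ of $Y$ and the variables $\beta_i$ with the following properties.
\begin{enumerate}
\item Each $\beta_i$ has the given law, and $a'$ agrees with $\beta_i$ on $Z_i$.
\item On each vertex and each edge, $a'$ has the same law as $a$.
\item The labels $\big(a'|_{\{v\}^+},\ (\beta_i)_{Z_i\cap\{v\}^+\not=\emptyset}\big)$ form a Markov field.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $p_i$ for the projection onto $Z_i$. Call a set \emph{thick} if it has the form $A^+\cup B^+$ for intersecting finite convex sets $A,B\subset Y$. By Lemma \ref{nosquare}, thick sets are convex. We need three observations.

\smallskip
(a) \emph{If a convex set $K\subset Y$ is disjoint from $Z_i$, then $p_i(K)$ is a cube.}
Let $k$ be a wall which separates $K$ from $Z_i$. If $k$ crossed $h_i$, then the two carriers and $Y$ would have a common vertex, and $k$ would cross $Z_i$. So $k$ and $h_i$ are disjoint. The walls which cross $p_i(K)$ cross both of them, and hence they pairwise cross by Lemma \ref{nosquare}.

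\smallskip
(b) \emph{If $Z_i$ and $Z_j$ are distinct and meet a thick set $U=A^+\cup B^+$, then $p_i(Z_j)\subset U$.}
There are five pairwise disjoint walls separating $Z_i$ from $Z_j$. Each of the three middle ones crosses $A$ or $B$, so two of them, $m$ and $m'$, cross $A$, say. Let $k$ be a wall which crosses both $Z_i$ and $Z_j$. Then $k$ crosses $m$ and $m'$. A wall separating $A$ from the carrier of $k$ would cross $m$ and $m'$ as well, in contradiction to Lemma \ref{nosquare}. So $k$ crosses $A^+$. Thus $p_i(Z_j)$ meets $U$, and all walls which cross it also cross $U$. This implies (b).

\smallskip
(c) \emph{On a finite convex subset of $Z_i$, each value of $\beta_i$ has positive $\PP$-probability.}
This holds on cubes by assumption. A finite convex set which is not a cube is crossed by two disjoint walls. So it is the union of two intersecting proper convex subsets, and (c) follows by induction from the Markov property.

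\smallskip
For a thick set $U$ which meets $Z_i$ put
\[M_i^U(\beta,a)=\frac{{\rm Prob}(\beta_i=\beta)\ {\bf 1}[\,a=\beta\text{ on }Z_i\cap U\,]}{\PP(a|_{Z_i\cap U})}.\]
Define a measure on the labelings of $U$ together with the values of those $\beta_i$ for which $Z_i$ meets $U$ by
\[\nu_U=\PP(a|_U)\prod_{Z_i\cap U\not=\emptyset}M_i^U(\beta_i,a).\]
We claim that for thick sets $U\subset U'$, the measure $\nu_U$ is the marginal of $\nu_{U'}$.

We first remove the factors of those $Z_i$ which meet $U'$ but not $U$. Among the remaining ones, let $Z_i$ have maximal distance to $U$. For any other remaining $Z_j$, choose points $u\in U$ and $y\in Z_j$ which realize the distance between $U$ and $Z_j$. By maximality, the convex hull of $\{u,y\}$ is disjoint from $Z_i$. By (a), the projections to $Z_i$ of $U$, of this convex hull and of $Z_j$ form a chain of three cubes. Hence the projections of $U$ and of all the sets $Z_j\cap U'$ lie in a convex set $E\subset Z_i\cap U'$ of diameter at most $6d$.

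All other factors, and the labels on $U$, only depend on the labels on the convex set $U'\cap p_i^{-1}(E)$. This set meets $Z_i\cap U'$ in $E$. By the Markov property and (c), the conditional expectation of $\sum_\beta M_i^{U'}(\beta,a)$ given these labels equals
\[{\rm Prob}(\beta_i=a\text{ on }E)\big/\PP(a|_E)=1 .\]
So the factor can be removed.

Now let $Z_i$ meet $U$. By (b), the labels on $U$ and the other remaining factors only depend on the labels on $U'\cap p_i^{-1}(Z_i\cap U)$. By the Markov property and (c), the conditional expectation of $M_i^{U'}(\beta,a)$ given these labels equals $M_i^U(\beta,a)$. Doing this for each $i$ proves the claim.

The set $\{v\}^+$ has diameter at most $2d$, so it meets at most one $Z_i$. Hence $\nu_{\{v\}^+}$ is a probability measure for which the labeling has law $\PP$ and $\beta_i$ has its given law. Thus the measures $\nu_U$ define a joint law which satisfies (1) and (2).

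Finally let $A,B$ be intersecting finite convex sets. If $Z_i$ meets both $A^+$ and $B^+$, then it meets $A^+\cap B^+=(A\cap B)^+$. The Markov property, applied to $A^+,B^+$ and to their intersections with each $Z_i$, gives
\[\nu_{A^+\cup B^+}=\nu_{A^+}\,\nu_{B^+}\big/\nu_{(A\cap B)^+}.\]
This is (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{closing}]
We use induction on the maximal dimension of a cube in $Y$. If this dimension is zero, then $Y$ is a point and there is nothing to show.

We begin with two reductions. First, replace the label at $v$ by the labeling of the $r$-fold thickening of $v$. By Lemma \ref{nosquare}(2) the new field is Markov. Any labeling by these new labels which is compatible along edges comes from a labeling by the old ones. So it suffices to match the laws on vertices and edges.

Second, we may replace $H$ by a subgroup of finite index, since we can afterwards average over cosets. Thus we may assume that $H$ lies in the commutator subgroup of $W$, so that it does not exchange the sides of a wall. By Theorem \ref{separable}, we may also assume that there is an $H$-invariant coloring of the walls crossing $Y$ with finitely many colors, such that the carriers of distinct walls of the same color have distance at least $5d$.

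We now use a second induction on the number of colors. If there are no colors, then $Y$ is a point. Otherwise cut $Y$ along all walls of one color. The resulting \emph{pieces} are convex and have one color less, and their stabilizers act cocompactly on them. The pieces are the vertices of a tree $\mathcal T$ on which $H$ acts with finite quotient. The edges of $\mathcal T$ are the walls along which we have cut.

Let $h$ be one of these walls. Its carrier in $Y$ is the product of an edge with a convex set $Z$ of smaller dimension, on which the stabilizer of $h$ acts cocompactly. The pairs of labels at the ends of the dual edges form a Markov field on $Z$. By the first induction, there is a periodic field $\beta_h$ on the carrier which has the same law on the product of the edge with each subset of $Z$ of diameter at most $6d$. Choose these fields equivariantly under $H$.

Apply Lemma \ref{modify} to a piece $Y_0$, the restriction of the given field, and the variables $\beta_h$ of the adjacent walls. We obtain a Markov field which is invariant under the stabilizer of $Y_0$. By the second induction, there is a periodic field with the same laws on vertices and edges. Its labels are compatible along edges. So it is a finite probability space $\Omega(Y_0)$ whose elements consist of a labeling of $Y_0$ together with a value of $\beta_h$ for each adjacent wall $h$. This value agrees with the labeling on the side of the carrier contained in $Y_0$. The labeling has the given law on vertices and edges, and each $\beta_h$ has its prescribed law. Choose the spaces $\Omega(Y_0)$ equivariantly as well.

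The subgroup of the stabilizer of $Y_0$ which acts trivially on $\Omega(Y_0)$ has finite index in this stabilizer. By Theorem \ref{separable}, there is a normal subgroup $H'<H$ of finite index such that for every piece $Y_0$, its stabilizer in $H'$ acts trivially on $\Omega(Y_0)$. Then the stabilizer of $h$ in $H'$ acts trivially on the set $\Omega(h)$ of values of $\beta_h$. Thus the finite graph $H'\backslash\mathcal T$ carries a finite set at each vertex and each edge, with maps from the sets at the vertices to the sets at the incident edges.

Our probability measures satisfy the \emph{glueing equation}: for each edge, the measures at its two endpoints have the same image in the set at the edge. This is a finite system of linear equations with integer coefficients. So our solution is a convex combination of rational solutions in probability measures.

Consider a rational solution with common denominator $n$. Represent the measure at each vertex by $n$ points, each decorated with an element of the set at this vertex. By the glueing equation, along each edge there is a bijection between the two sets of $n$ points which preserves the value of $\beta_h$. These bijections define an $n$-sheeted covering of $H'\backslash\mathcal T$. Its pull-back to $\mathcal T$ consists of $n$ copies of $\mathcal T$, which are permuted by $H'$. Each copy determines a labeling of $Y$ which agrees on each carrier with the corresponding value of $\beta_h$. The uniform measure on these copies is an $H'$-invariant periodic field, and it induces the given rational measures on the pieces.

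Take the convex combination of these fields. It has the correct law on the vertices and edges in the pieces. On an edge dual to a wall $h$ along which we have cut, its law is given by $\beta_h$, and this is correct as well. Averaging over $H/H'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{perturb}]
Apply Proposition \ref{closing} with $r=1$ to the field from Proposition \ref{field}, and choose one of the values of the resulting periodic field. This is a labeling of $W$ which is invariant under a subgroup $\Lambda'<\Lambda$ of finite index.

The label at $v$ determines the coset $\Gamma x_v$ and the elements $x_v^{-1}x_w$ for $w\in\St(v)$. The labels at adjacent vertices are compatible, and each square lies in the stars of its edges. As the cube complex is simply connected, there is a configuration $x$ on $W$ which induces the labeling, and it is unique up to the action of $\Gamma$. Hence there is a homomorphism $\rho':\Lambda'\to\Gamma$ with
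\[x_{\gamma v}\,\rho(\gamma)=\rho'(\gamma)\,x_v\qquad(\gamma\in\Lambda',\ v\in W).\]
The map $\Phi'(v)=x_v\Phi(v)$ is $\rho'$-equivariant. For adjacent $v,w$, admissibility gives $x_v^{-1}x_w=\exp(Y)$ with $|Y|_v\leq2\epsilon R$. Therefore
\[\Phi'(v)^{-1}\Phi'(w)=\exp\big(\Ad(\Phi(v))^{-1}Y\big)\,\Phi(v)^{-1}\Phi(w).\]
The first factor lies in $V$ if $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Selberg's lemma we may assume that $\Gamma$ is torsion free and that $G$ has trivial center. Choose $t>0$ with $e^{2t}\leq1+\ell(W)$, and let $N$ and $\Phi_0$ be as in Proposition \ref{model}. These data only depend on $W$.

If $\dim G$ is large, then $\g$ is a classical Lie algebra. It contains in the standard way either $\mathfrak{sl}(m,\mathbb R)$ with $m>N$, or $\mathfrak{so}(p,p')$ with $p\geq N$ and $p'\geq1$. For $\mathfrak{so}^*(2m)$ one uses the subalgebra $\mathfrak u(m-1,1)$. This gives a non-trivial homomorphism $\iota:SO^0(N,1)\to G$ such that the complexified standard representation of $\g$ restricts to a sum of standard and trivial representations. So the eigenvalues of ${\rm ad}(H)$ on $\g$ lie in $[-2,2]$, and each step $u$ of $\iota\circ\Phi_0$ satisfies $\Vert\Ad(u)\Vert\leq e^{2t}$. The theorem now follows from Theorem \ref{perturb} and Lemma \ref{criterion}.
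\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite[Section 19]{JS06}, there is a closed simplicial pseudomanifold of dimension $k-1$ which is a flag complex with $7$-large one-skeleton. The quotient of the cube complex of the corresponding group $W$ by a torsion free subgroup of finite index is a closed aspherical pseudomanifold of dimension $k$. It has a non-zero fundamental class modulo two, so its fundamental group has cohomological dimension $k$. Thus (1) follows from Theorem \ref{main}.

For (2) let $L$ be a $4$-regular graph of girth at least seven. The Euler characteristic of $W$ is $1-|S|/2+2|S|/4=1$. Hence every torsion free subgroup of finite index has cohomological dimension two and positive second $L^2$-Betti number. It is virtually RFRS \cite{A08}. Fisher, Linton and S\'anchez-Peralta \cite{FLS26} showed that a finitely generated virtually RFRS group of cohomological dimension at most two is coherent only if its second $L^2$-Betti number vanishes. So these subgroups are incoherent, and Theorem \ref{main} completes the proof.
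\end{proof}

\section{Concluding remarks}\label{remarks}

Propositions \ref{model} and \ref{closing} hold for all hyperbolic right angled Coxeter groups. The stronger assumption on $L$ enters only in Step 1 of the proof of Proposition \ref{starmeasure}. If $L$ is a pentagon, then the sets $n(C)$ of two disjoint edges overlap in three vertices which do not form a clique, and the two product formulas prescribe different laws on the overlap. For this reason we can not treat the reflection group of the right angled dodecahedron.

Nevertheless, we conjecture that Theorem \ref{main} holds for all hyperbolic groups which act geometrically on a ${\rm CAT}(0)$ cube complex. This would give closed hyperbolic three-manifold groups in all cocompact lattices in simple Lie groups of large dimension.

Some lower bound for the dimension in Theorem \ref{main} is necessary, since the cohomological dimension of $W$ can be arbitrarily large. Our bound comes from Proposition \ref{model}, and it is certainly far from optimal. Cocompactness of $\Gamma$ is used to make the set of labels finite, and we do not know whether Theorem \ref{perturb} extends to non-uniform lattices.

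\end{document}
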